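\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\adj}{\mathsf A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{{\bf An explicit solution of the finite-dimensional basis problem via expander codes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in deterministic polynomial time, $n$-dimensional normed spaces in which every basis has basis constant at least
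$$n^{\frac12-O(1/\log\log n)}.$$
The exponent $\frac12$ is optimal. Spaces of this kind were known from the probabilistic arguments of Gluskin and Szarek. Our spaces have few operators: every operator of moderate norm is close to a multiple of the identity on a subspace of small codimension. They are therefore also nearly as far as possible from having a complex structure, or an absolutely irreducible group of isometries.

The space is a real expander code with the $\ell_\infty$ norm. With the $\ell_q$ norm, $q>2$, the same code attains the optimal exponent $\frac12-\frac1q$. For the analysis we take the spread-boosting argument of Guruswami, Lee and Razborov and apply it to the endomorphisms of the code in place of its codewords.
\end{abstract}

\smallskip
\noindent {\it Mathematics Subject Classification (2020) codes:} 46B07, 46B15, 05C48, 68R05.

\section{Introduction}

The {\em basis constant} of an $n$-dimensional normed space is the least $K$ for which the space has a basis whose partial sum projections all have norm at most $K$. By John's theorem it never exceeds $\sqrt n$. The finite-dimensional basis problem asked whether it is bounded independently of $n$. Gluskin \cite{Glu81b} and Szarek \cite{Sza83} showed that it is not, and Szarek obtained the sharp order $\sqrt n$. Their examples are variants of the random spaces of \cite{Glu81a}. Such spaces have very few operators \cite{Sza86,MS94}, and they are the building blocks of Szarek's Banach space with the bounded approximation property and no basis \cite{Sza87}. See \cite{MT03} for a survey.

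These proofs take a union bound over a net of operators. They show that most spaces in a large family are badly behaved, but do not identify any one of them. The derandomization of constructions of normed spaces is one of the topics of Szarek's ICM address \cite[Sec.~4]{Sza06}; the non-constructive nature of Gluskin's method is also discussed in the recent survey \cite{LS26}. Here we solve the explicit version of the basis problem, with the optimal exponent. Throughout, {\em explicit} means computable deterministically in time polynomial in the dimension.

\subsection{Earlier work and our results}

Bohnenblust \cite{Boh41} found subspaces of $\ell_p^N$ with no nontrivial projections of norm one, so that their basis constant exceeds $1$. Quantitative and other developments of this line of work can be found in \cite{Kob15,Kob26}; the lower bounds it gives are close to $1$. Classical spaces of matrices have large {\em unconditional} basis constants \cite{GL74}, but their ordinary basis constants are bounded. We know of no earlier explicit spaces with basis constant $n^{\Omega(1)}$.

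The closest work in method is that of Guruswami, Lee and Razborov \cite{GLR10}, continued in \cite{GLW08}. They used expander codes over the reals to construct almost Euclidean subspaces of $\ell_1^N$. We show that a suitable code of the same type has essentially no operators other than scalars.

For a subspace $X\subseteq\R^N$, let $X_q$ denote $X$ with the $\ell_q$ norm. For a linear map $T:X\to X$, let $\|T\|_{X_q}$ be its norm on $X_q$, and let $s_1(T)\ge s_2(T)\ge\cdots$ be its singular values with respect to the standard inner product.

\begin{theorem}\label{thm:main}
For every fixed $\eta>0$ and all large $N$ there is an explicit subspace $X\subseteq\R^N$, of even dimension $n\ge(1-\eta)N$, with the following property. For every $2<q\le\infty$ and every linear $T:X\to X$ there is $\lambda\in\R$ such that
\begin{equation}\label{eq:main}
s_j(T-\lambda\Id)\le\Lambda\,\frac{\sqrt N}{j^{1-1/q}}\,\|T\|_{X_q}\qquad(1\le j\le n),
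\end{equation}
where $\Lambda=N^{O(1/\log\log N)}$ does not depend on $q$ or $T$.
\end{theorem}

\begin{cor}\label{cor:main}
Let $X$ be as in Theorem \ref{thm:main} and let $2<q\le\infty$. The following hold on $X_q$ with some $\theta\ge n^{\frac12-\frac1q-O(1/\log\log n)}$.
\begin{enumerate}
\itemsep=0ex
\item[(a)] Every projection of rank $m$ has norm at least $\theta\min\{m,n-m\}/n$. In particular, the basis constant is at least $\theta/2$.
\item[(b)] Every operator whose square is $-\Id$ has norm at least $\theta$.
\item[(c)] Every compact group of operators that commutes only with scalars contains an element of norm at least $\theta/4$.
\end{enumerate}
\end{cor}

For random spaces, the counterparts of (b) and (c) are due to Szarek \cite{Sza86} and Mankiewicz \cite{Man84}. Every $n$-dimensional subspace of $\ell_q^N$ is within distance $n^{1/2-1/q}$ of a Euclidean space, by Lewis \cite{Lew78} for $q<\infty$ and by John for $q=\infty$. So the exponent is optimal for the basis constant and in (b) and (c).

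Changing one parameter of the construction gives two variants.

\begin{theorem}\label{thm:variants}
Fix $\eta>0$.
\begin{enumerate}
\itemsep=0ex
\item[(a)] For every fixed $\eps>0$, Theorem \ref{thm:main} holds with $\Lambda=N^\eps$ for an explicit subspace defined by equations in $O(1)$ variables each.
\item[(b)] A polynomial time algorithm using $2^{O(\sqrt{\log N})}$ random bits produces, with probability $1-o(1)$, a subspace as in Theorem \ref{thm:main} with $\Lambda=2^{O(\sqrt{\log N})}$.
\end{enumerate}
\end{theorem}

\subsection{Ideas of the proof}

\subsubsection{Boosting for vectors}

Following Tanner \cite{Tan81} and Sipser and Spielman \cite{SS96}, we put the coordinates on the edges of a $d$-regular expander and require the $d$ values at each vertex to lie in a fixed inner subspace of $\R^d$. The spread-boosting theorem of \cite{GLR10} says, roughly, that a codeword within distance $\delta$ of a sparse vector is within distance $O(\delta)$ of a much sparser one. The reason is that most vertices see few coordinates of the support, and at such vertices the inner subspace forces those coordinates to be small.

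\subsubsection{Boosting for operators}

Write $X=\ker H^{\mathsf T}$. An operator of norm one on $X_\infty$ gives a solution $(C,M)$ of the linear system
$$CH=HM$$
in which the columns of $C$ have $\ell_1$ norm at most one. Such a solution is close to a sparse one. The system is local on the set $V\times V$ of pairs of vertices, so we may try to shrink the support of the solution as above.

There are two obstacles, because the system does have sparse solutions. First, every matrix $h$ gives a solution $(Hh,hH)$, which represents the zero operator. We work modulo these, and so in each round we must glue local corrections into one global correction. Second, there is the solution $(\Id,\Id)$. The code looks the same near almost any two vertices $u$ and $v$, so locally there is also a solution that copies the neighborhood of $u$ to that of $v$. We exclude it for $u\ne v$ by choosing a graph whose generators expand on ordered pairs of distinct vertices as well.

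Each round shrinks the support by a factor $d^{\Omega(1)}$ and increases the error by a constant factor. After $O(\log N/\log d)$ rounds only the diagonal and a few rows and columns remain. We take $d\approx\sqrt{\log N}$, so that the inner subspace can be found by exhaustive search.

\subsubsection{Connections to product codes}

The maps $h\mapsto(Hh,hH)$ and $(C,M)\mapsto CH-HM$ form a real analogue of the hypergraph product of Tillich and Z\'emor \cite{TZ14}. Deducing small-set expansion of a product complex from local conditions is a familiar strategy for quantum and locally testable codes \cite{LTZ15,DELLM22,PK22}. Our boosting theorem is a Euclidean statement of this kind. The splitting of an $\ell_1$-bounded matrix into a sparse part and a small part is standard in the study of Gluskin spaces; see, for example, \cite{Tik19}.

\subsection{Organization}

Section \ref{sec:prelims} describes the graph and proves the combinatorial facts we need. Section \ref{sec:inner} constructs the inner subspace. Section \ref{sec:boost} proves the boosting theorem and deduces the results above. Section \ref{sec:discussion} discusses the remaining gap.

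\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}

We may assume that $\eta$ is smaller than a suitable absolute constant, and in particular that $\eta\le10^{-6}$. Constants hidden in $O(\cdot)$, $\Omega(\cdot)$ and $\lesssim$ depend only on $\eta$. The degree $d$ is even and larger than a constant depending on $\eta$. We set
$$r=\lfloor\eta d/4\rfloor,\qquad\rho=r/d,\qquad t=d^{0.6}.$$
We write $[d]=\{1,\dots,d\}$, and $\bar S$ for the complement of a set $S$. For a matrix $Y$, $\|Y\|$ is the Euclidean operator norm and $\|Y\|_F$ is the Frobenius norm. For a vector or matrix $Y$, $Y_S$ is its restriction to the rows in $S$.

\subsection{Expanders on the projective line}

Let $d-1$ and $\ell\ge d^{10}$ be primes congruent to $1$ modulo $4$. For $i\in[d]$, let $i^*\in[d]$ be the index with $|i-i^*|=d/2$. We use Ramanujan graphs in the following form.

\begin{theorem}[\cite{LPS88}; see also \cite{DSV03}]\label{thm:lps}
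There are distinct elements $g_1,\dots,g_d\in PGL_2(\F_\ell)$, computable in time $\ell^{O(1)}$, with $g_{i^*}=g_i^{-1}$, that generate a group containing $PSL_2(\F_\ell)$. The adjacency operator of the resulting Cayley graph has norm at most $2\sqrt{d-1}$ on the functions that have mean zero on each coset of $PSL_2(\F_\ell)$.
\end{theorem}

Let $V$ be the projective line over $\F_\ell$, let $\nu=|V|=\ell+1$, and let $\Delta$ be the diagonal of $V\times V$. Let $P_i$ be the permutation matrix of $g_i$ on $V$, and put
$$\adj=\sum_iP_i,\qquad\adj_2=\sum_iP_i\otimes P_i.$$
The group $PSL_2(\F_\ell)$ is transitive on $V$ and on $(V\times V)\setminus\Delta$. Pulling functions back to the group, we see that $\adj$ and $\adj_2$ have norm at most $2\sqrt d$ on the functions of mean zero on these two sets, respectively. In particular,
\begin{equation}\label{eq:mixing}
\langle\one_U,\adj\one_U\rangle\le3\sqrt d\,|U|\qquad\text{for }U\subseteq V,\ |U|\le\nu/d.
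\end{equation}

Our graph has edge set $E=V\times[d/2]$, where $(v,i)$ joins $v$ to $g_iv$. The edge with label $i$ at $v$ is $e_i(v)=(v,i)$ if $i\le d/2$, and $e_i(v)=(g_iv,i^*)$ otherwise. Thus $e_i(v)=e_{i^*}(g_iv)$ for all $i$. Call $v$ {\em simple} if $v,g_1v,\dots,g_dv$ are distinct. A nontrivial projective transformation has at most two fixed points, so at most $2d^2$ vertices are not simple.

\subsubsection{Closed sets of vertices}

Call $U\subseteq V$ {\em closed} if for every $v\notin U$ there are at most $t$ labels $i$ with $g_iv\in U$.

\begin{lemma}\label{lem:closure}
Every $U_0\subseteq V$ with $|U_0|\le\nu/(2d)$ lies in a closed set of size at most $2|U_0|$.
\end{lemma}

\begin{proof}
The empty set is closed, so assume $U_0\ne\emptyset$. Start with $U=U_0$ and add violating vertices one at a time. Each addition increases $\langle\one_U,\adj\one_U\rangle$ by more than $2t$. After $|U_0|$ additions this quantity would exceed $t|U|$, contrary to \eqref{eq:mixing}.
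\end{proof}

\subsubsection{Shrinking sets of pairs}

For $B\subseteq V\times V$ and $u,v\in V$, define
\begin{gather*}
I_B(u,v)=\{i:(g_iu,v)\in B\},\qquad J_B(u,v)=\{j:(u,g_jv)\in B\},\\
F_B(u,v)=\{(i,j):i\notin I_B(u,v),\ j\notin J_B(u,v),\ (g_iu,g_jv)\in B\}.
\end{gather*}

\begin{defn}\label{def:light}
The pair $(u,v)$ is {\em light for $B$} if $u$ and $v$ are simple, the sets $I_B(u,v)$ and $J_B(u,v)$ have size at most $3t$, and $F_B(u,v)$ has at most $2d^{1.1}$ elements, at most $t$ of which have the form $(i,i)$.
\end{defn}

For $D\subseteq V$ put $B(D)=\Delta\cup(D\times V)\cup(V\times D)$. A sparse set of pairs, once slightly enlarged, can be reduced to a set of this form in a few rounds of removing light pairs.

\begin{theorem}\label{thm:chain}
Let $1\le k\le\nu/d^5$, and let $Z\subseteq V\times V$ have size at most $d^2k\nu$. There are a closed set $D$ containing all non-simple vertices, with $|D|\le16d^3k$, and a chain
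$$B_0\supseteq B_1\supseteq\dots\supseteq B_m=B(D),\qquad m=O(\log\nu/\log d),$$
such that $Z\subseteq B_0$ and, for each $a<m$, every pair outside $B_{a+1}$ is light for $B_a$.
\end{theorem}

\begin{proof}
The {\em lines} of a vertex $v$ are $\{v\}\times V$ and $V\times\{v\}$. Put $\kappa=\lfloor\nu/d\rfloor$. Call $A\subseteq(V\times V)\setminus\Delta$ {\em scattered} if it has at most $\kappa$ points on every line. Consider the symmetric nonnegative matrix
$$\mathsf K=t^{-1}(\adj\otimes\Id+\Id\otimes\adj+\adj_2)+d^{-1.1}\,\adj\otimes\adj.$$
We claim that for scattered $A$,
\begin{equation}\label{eq:scattered}
\langle\one_A,\mathsf K\one_A\rangle\le15d^{-0.1}|A|\le d^{-0.05}|A|.
\end{equation}
The quadratic forms of $\adj\otimes\Id$ and $\Id\otimes\adj$ at $\one_A$ are at most $3\sqrt d|A|$, by \eqref{eq:mixing} applied on each line. The same bound holds for $\adj_2$, since $A$ has density at most $2/d$ in $(V\times V)\setminus\Delta$. The matrix $\adj\otimes\adj$ has norm at most $4d$ on the invariant subspace $\one^\perp\otimes\one^\perp$, and norm $d^2$ on its orthogonal complement. The component of $\one_A$ in that complement has squared length at most
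$$\sum_{\text{lines }L}\frac{|A\cap L|^2}{\nu}\le\frac{2|A|}d.$$
So the quadratic form of $\adj\otimes\adj$ is at most $6d|A|$, and \eqref{eq:scattered} follows.

Delete from $Z$ its points on the diagonal and on the lines that contain at least $\kappa$ points of $Z$. The remaining set $Z'$ is scattered. Starting from $A=Z'$, keep adding pairs $x\notin A$ such that $(\mathsf K\one_A)(x)>1$ and $A\cup\{x\}$ is scattered. Each addition increases $\langle\one_A,\mathsf K\one_A\rangle$ by more than $2$. By \eqref{eq:scattered}, the process stops at a set $A_0$ with $|A_0|\le2|Z'|$.

Take the non-simple vertices, together with the vertices that have a line containing at least $\kappa$ points of $Z$ or at least $\kappa$ points of $A_0$. Their number is at most
$$2d^2+6|Z|/\kappa\le8d^3k\le\nu/(2d).$$
Let $D$ be a closed superset given by Lemma \ref{lem:closure}. Then $Z\subseteq A_0\cup B(D)$. If $x\notin A_0\cup B(D)$, then $A_0\cup\{x\}$ is scattered, and hence $(\mathsf K\one_{A_0})(x)\le1$.

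Now define
$$A_{a+1}=\{x\in A_a:(\mathsf K\one_{A_a})(x)>1\},\qquad B_a=A_a\cup B(D).$$
By \eqref{eq:scattered}, $|A_{a+1}|\le d^{-0.05}|A_a|$, so $A_m=\emptyset$ for some $m=O(\log\nu/\log d)$. By induction on $a$, every $x\notin B_{a+1}$ satisfies $(\mathsf K\one_{A_a})(x)\le1$.

Let $x=(u,v)\notin B_{a+1}$. Then $u\ne v$, and both vertices lie outside $D$ and are simple. The sets $A_a$, $D\times V$, $\Delta$ and $V\times D$ contribute at most $t$, $t$, $1$ and $0$ labels to $I_{B_a}(u,v)$. The bound for $J_{B_a}(u,v)$ is symmetric. If $(i,j)\in F_{B_a}(u,v)$, then $g_iu,g_jv\notin D$, so $(g_iu,g_jv)\in A_a\cup\Delta$. The set $A_a$ accounts for at most $d^{1.1}$ such pairs, at most $t$ of them with $i=j$. The diagonal accounts for at most $d$, none with $i=j$. Thus $x$ is light for $B_a$.
\end{proof}

\section{A rigid inner subspace}\label{sec:inner}

The inner subspace will be the orthogonal complement of the columns of a $d\times r$ matrix. We need it to be far from invariant under every nonzero matrix of the following two types.

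\begin{defn}
A $d\times d$ matrix is {\em admissible} if either
\begin{enumerate}
\itemsep=0ex
\item[(i)] it has at most $2d^{1.1}$ nonzero entries, with at most $3t$ in each row and each column and at most $t$ on the diagonal; or
\item[(ii)] it is diagonal and has trace zero.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:good}
With probability $1-o(1)$ as $d\to\infty$, a uniformly random $G\in\{\pm d^{-1/2}\}^{d\times r}$ has the following properties.
\begin{enumerate}
\itemsep=0ex
\item[(G1)] $\|G\|\le2$, and $\|G_Sy\|_2\ge\frac12\|y\|_2$ for all $y\in\R^r$ and all $S\subseteq[d/2]$ with $|S|\ge d/2-d^{0.99}$.
\item[(G2)] $\frac12\sqrt\rho\,\|c\|_2\le\|cG\|_2\le2\sqrt\rho\,\|c\|_2$ for every row vector $c$ with at most $d^{0.99}$ nonzero entries.
\item[(G3)] $\|G^{\mathsf T}CG\|_F\le25\rho\|C\|_F$ for every admissible $C$.
\end{enumerate}
Such a matrix can be found deterministically in time $2^{O(d^2)}$.
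\end{prop}

Property (G3) is close in spirit to the tensor product sketches for matrices with sparse rows and columns in \cite{DSBN15}.

\begin{proof}
We use two standard facts, in which $c_0,c_1>0$ are absolute constants. First, for $a\ge b$, all singular values of a random $a\times b$ sign matrix are within $c_1\sqrt b+s$ of $\sqrt a$, except with probability $2e^{-c_0s^2}$ \cite[Thm.~5.39]{Ver12}. Second, a convex $L$-Lipschitz function of independent signs exceeds its median by $s$ with probability at most $4e^{-c_0s^2/L^2}$ \cite{Tal95}.

Properties (G1) and (G2) concern $\exp(O(d^{0.99}\log d))$ submatrices. By the first fact, each of these fails with probability $e^{-\Omega(d)}$. So both properties hold with probability $1-o(1)$.

\medskip\noindent{\em Matrices of type (i).}
Let $\mathcal N$ be the set of matrices $C$ satisfying all of the following: $C$ is supported on $S\times\bar S$ for some $S\subseteq[d]$; it has at most $2d^{1.1}$ nonzero entries, at most $d^{0.15}$ in each row and column; its entries are integer multiples of $d^{-2}$ of absolute value at most $d^{-0.4}$; and $\|C\|_F\le1$. Then $|\mathcal N|\le\exp(O(d^{1.1}\log d))$. Bounding absolute row and column sums gives $\|C\|\le d^{-1/4}$ for $C\in\mathcal N$.

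Fix $C\in\mathcal N$ and a corresponding $S$, and condition on $G_{\bar S}$. This determines $Y=CG$, whose nonzero rows lie in $S$. Suppose that
\begin{equation}\label{eq:Y}
\|Y\|_F\le2\sqrt\rho\qquad\text{and}\qquad\|Y\|\le2d^{-1/4}.
\end{equation}
As a function of the signs in $G_S$, the quantity $\|G^{\mathsf T}Y\|_F$ is convex and $2d^{-3/4}$-Lipschitz. Its second moment is $\rho\|Y\|_F^2\le4\rho^2$, so its median is at most $3\rho$. It therefore exceeds $4\rho$ with probability $\exp(-\Omega(d^{3/2}))$. Since (G1) and (G2) imply \eqref{eq:Y}, a union bound shows that with probability $1-o(1)$ we have (G1), (G2) and
\begin{equation}\label{eq:net}
\|G^{\mathsf T}CG\|_F\le4\rho\qquad\text{for all }C\in\mathcal N.
\end{equation}

Assume this, and let $C$ be of type (i) with $\|C\|_F=1$. Split $C=C_1+C_2+C_3$ as follows. The matrix $C_1$ consists of the rows that have more than $d^{0.15}$ nonzero entries, or an entry of absolute value above $d^{-0.4}$, or a nonzero diagonal entry. There are at most $2d^{0.95}+d^{0.8}+t\le d^{0.99}$ such rows. The matrix $C_2$ consists of the columns of $C-C_1$ with more than $d^{0.15}$ nonzero entries. There are at most $2d^{0.95}$ such columns.

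Applying (G2) to the rows of $C_1$ and then to the columns of $C_1G$ gives $\|G^{\mathsf T}C_1G\|_F\le4\rho$. The same argument applies to $C_2^{\mathsf T}$. Round the entries of $C_3$ towards zero to multiples of $d^{-2}$, obtaining $C_3'$. This changes $G^{\mathsf T}C_3G$ by at most $4/d\le\rho$ in Frobenius norm. Since $C_3'$ has zero diagonal, it is four times the average of its restrictions to $S\times\bar S$ over all $S\subseteq[d]$. These restrictions lie in $\mathcal N$, so $\|G^{\mathsf T}C_3'G\|_F\le16\rho$ by \eqref{eq:net}. The total is $25\rho$.

\medskip\noindent{\em Matrices of type (ii).}
Let $\xi_1,\dots,\xi_d\in\{\pm1\}^r$ be the rows of $\sqrt d\,G$. Let $\Xi$ be the $d\times\binom r2$ matrix with entries $\xi_{ia}\xi_{ib}$, $a<b$. If $C=\mathrm{diag}(c)$ has trace zero, then $G^{\mathsf T}CG$ has zero diagonal and
$$\|G^{\mathsf T}CG\|_F^2=2d^{-2}\|\Xi^{\mathsf T}c\|_2^2.$$
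Write $\Xi\Xi^{\mathsf T}=\binom r2\Id+Y$, where $Y_{ii}=0$ and $Y_{ij}=\frac12(\langle\xi_i,\xi_j\rangle^2-r)$ for $i\ne j$. The rows of $\Xi$ are independent and isotropic. So in the expansion of $\Ex\tr Y^4$, each term with four distinct indices equals $\binom r2$. Each of the other $O(d^3)$ terms is at most $\Ex Y_{12}^4=O(r^4)$, by the H\"older and Khintchine inequalities. Thus $\Ex\tr Y^4=O(d^7)$, and $\|Y\|\le r^2/2$ with probability $1-O(1/d)$. In that case $\|G^{\mathsf T}CG\|_F^2\le2\rho^2\|c\|_2^2$.

\medskip\noindent{\em The search.}
After squaring, (G1)--(G3) say that $2^{O(d^2)}$ rational quadratic forms are positive semidefinite. We can test this for all $2^{dr}$ candidates in time $2^{O(d^2)}$.
\end{proof}

Fix a matrix $G$ satisfying (G1)--(G3). Let $W$ be the diagonal matrix whose first $d/2$ entries are $1$ and whose last $d/2$ entries are $1/8$, and set
$$\Gamma=WG.$$
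The rows of $\Gamma$ are denoted by $\Gamma_i$, and the inner subspace is $\ker\Gamma^{\mathsf T}$. The weights will be used in Lemma \ref{lem:preimage}.

The next theorem describes the approximate solutions of $C\Gamma=\Gamma M$ in which $C$ is admissible apart from a few rows and columns.

\begin{theorem}\label{thm:local}
Let $I,J\subseteq[d]$ have size at most $3t$, and let $C\in\R^{d\times d}$ and $M\in\R^{r\times r}$. Let $C^\circ$ be obtained from $C$ by setting the rows in $I$ and the columns in $J$ to zero. Suppose that $C^\circ$ is admissible, and put $\eps=\|(C\Gamma-\Gamma M)_{\bar I}\|_F$. Then $\|C^\circ\|_F\lesssim\eps$. Moreover, there is $h\in\R^{r\times d}$, supported on the columns in $J$ and equal to zero if $M=0$, such that
$$\|M-h\Gamma\|_F+\|(C-\Gamma h)_{\bar I}\|_F\lesssim\eps.$$
\end{theorem}

\begin{proof}
Conjugation by $W$ preserves supports and diagonals, and multiplication by $W$ changes norms by bounded factors. Replacing $C$ by $W^{-1}CW$ and $h$ by $hW$, we may therefore prove the statement with $G$ in place of $\Gamma$. We may also assume that the rows of $C$ in $I$ vanish. Let $G'$ be $G$ with its rows in $I$ set to zero, so that $\eps=\|CG-G'M\|_F$.

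Let $Q$ be the orthogonal projection of $\R^r$ onto the orthogonal complement of the rows of $G_J$. Then $CGQ=C^\circ GQ$, and so
\begin{equation}\label{eq:Q}
\|C^\circ GQ-G'MQ\|_F\le\eps.
\end{equation}
Multiply on the left by $G'^{\mathsf T}$. By (G1), all eigenvalues of $G'^{\mathsf T}G'$ are at least $1/4$. Also $G'^{\mathsf T}C^\circ=G^{\mathsf T}C^\circ$. Hence (G3) gives
$$\|MQ\|_F\le100\rho\|C^\circ\|_F+8\eps.$$
For a row $c$ of $C^\circ$, the quantity $\|cGQ\|_2$ is the minimum of $\|(c+c')G\|_2$ over $c'$ supported on $J$. By (G2) this is at least $\frac12\sqrt\rho\,\|c\|_2$. Using \eqref{eq:Q} again,
$$\tfrac12\sqrt\rho\,\|C^\circ\|_F\le\eps+2\|MQ\|_F\le17\eps+200\rho\|C^\circ\|_F.$$
Since $200\rho\le\sqrt\rho/5$, we get $\|C^\circ\|_F\lesssim\eps$, and then $\|MQ\|_F\lesssim\eps$.

The rows of $G_J$ are linearly independent by (G2). So there is a unique $h$ supported on the columns in $J$ with $hG=M-MQ$. It satisfies $\|M-hG\|_F\lesssim\eps$. Finally,
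$$(C-C^\circ-G'h)G=(CG-G'M)-C^\circ G+G'MQ$$
has Frobenius norm $O(\eps)$. Every row of $C-C^\circ-G'h$ is supported on $J$, so by (G2) this matrix has norm $O(\eps)$ too. Hence $\|C-G'h\|_F\lesssim\eps$.
\end{proof}

\section{Boosting rigidity via expanders}\label{sec:boost}

\subsection{The Tanner subspace and its operators}

Until the proofs of the main theorems at the end of this section, $N=|E|=d\nu/2$. For $y=(y_v)_{v\in V}$ with $y_v\in\R^r$, define $Hy\in\R^E$ by
\begin{equation}\label{eq:H}
(Hy)_{e_i(v)}=\Gamma_iy_v+\Gamma_{i^*}y_{g_iv}.
\end{equation}
The two descriptions of an edge give the same value, and $\|H\|\le4$. Our subspace is
$$X=\ker H^{\mathsf T}=\Big\{x\in\R^E:\ \sum_{i=1}^dx_{e_i(v)}\Gamma_i=0\ \text{ for every }v\in V\Big\}.$$

\begin{lemma}\label{lem:preimage}
For every $S\subseteq E$ with $|S|\le\nu/(4d)$ there is $U\subseteq V$ with $|U|\le4|S|$ such that $\|y_{\bar U}\|_2\le4\|(Hy)_{\bar S}\|_2$ for all $y$. In particular $H$ is injective, and $\dim X=(d/2-r)\nu$.
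\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:closure} to the endpoints of $S$ to get a closed set $U$. Consider the edges $(v,i)$, $i\le d/2$, with both endpoints outside $U$. None of them is in $S$. Each $v\notin U$ occurs with at least $d/2-t$ labels $i$. By (G1), the first terms of \eqref{eq:H} on these edges form a vector of length at least $\frac12\|y_{\bar U}\|_2$. The second terms form a vector of length at most $\frac18\|G\|\,\|y_{\bar U}\|_2\le\frac14\|y_{\bar U}\|_2$. This proves the inequality, and the case $S=\emptyset$ gives injectivity.
\end{proof}

We consider pairs $(C,M)$, where $C$ is an $E\times E$ matrix and $M=(M_{uv})_{u,v\in V}$ has $r\times r$ blocks. The {\em defect} of the pair is $\mathcal E=CH-HM$. It consists of row vectors $\mathcal E_{e,v}\in\R^r$, and for $e=e_i(u)$ we have
\begin{equation}\label{eq:defect}
\mathcal E_{e,v}=\sum_{j=1}^dC_{e,e_j(v)}\Gamma_j-\Gamma_iM_{uv}-\Gamma_{i^*}M_{g_iu,v}.
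\end{equation}
If $h=(h_{uf})_{u\in V,f\in E}$ is any matrix whose blocks $h_{uf}$ are column vectors in $\R^r$, then $(Hh,hH)$ has defect zero.

\begin{defn}\label{def:carried}
A pair $(C,M)$ is {\em carried by} $B\subseteq V\times V$ if
\begin{enumerate}
\itemsep=0ex
\item[(i)] $M_{uv}\ne0$ implies $(u,v)\in B$, and
\item[(ii)] $C_{ef}\ne0$ implies that for each endpoint $v$ of $f$ there is an endpoint $u$ of $e$ with $(u,v)\in B$.
\end{enumerate}
For an arbitrary pair, set
$$\delta_B(C,M)=\min\big\{\|C-Hh-C'\|_F+\|M-hH-M'\|_F\big\},$$
where the minimum is over all $h$ and all $(C',M')$ carried by $B$.
\end{defn}

Let $C^{uv}$ be the $d\times d$ matrix with entries $C_{e_i(u),e_j(v)}$. If $(C,M)$ is carried by $B$, the last term of \eqref{eq:defect} vanishes for $i\notin I_B(u,v)$. Every edge has the form $e_i(u)$ in exactly two ways. So the local errors
$$\eps_{uv}=\big\|(C^{uv}\Gamma-\Gamma M_{uv})_{\overline{I_B(u,v)}}\big\|_F$$
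satisfy
\begin{equation}\label{eq:localerrors}
\sum_{u,v}\eps_{uv}^2\le2\|\mathcal E\|_F^2.
\end{equation}

\subsection{The boosting theorem}

The following is our counterpart of the spread-boosting theorem of \cite{GLR10}. Its constant does not depend on $d$.

\begin{theorem}\label{thm:boost}
Let $B'\subseteq B\subseteq V\times V$, and suppose that every pair of vertices outside $B'$ is light for $B$. If $CH=HM$, then $\delta_{B'}(C,M)\lesssim\delta_B(C,M)$.
\end{theorem}

\begin{proof}
A pair $(C',M')$ attaining the minimum in $\delta_B(C,M)$ has defect of Frobenius norm at most $4\delta_B(C,M)$. Also $\delta_{B'}(C,M)\le\delta_B(C,M)+\delta_{B'}(C',M')$. After a change of notation, it is therefore enough to prove
\begin{equation}\label{eq:goal}
\delta_{B'}(C,M)\lesssim\|\mathcal E\|_F
\end{equation}
for every pair $(C,M)$ carried by $B$, where $\mathcal E$ is its defect. We omit the subscript $B$ from $I$, $J$ and $F$.

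\medskip\noindent{\em Local corrections.}
Let $(u,v)\notin B'$. Suppose that $C^{uv}_{ij}\ne0$, with $i\notin I(u,v)$ and $j\notin J(u,v)$. Definition \ref{def:carried}(ii), applied to the endpoint $g_jv$, shows that $(i,j)\in F(u,v)$.

For $i\notin I(u,v)$, row $i$ of $F(u,v)$ is contained in $J(g_iu,v)$. The pair $(g_iu,v)$ lies outside $B$, so it is light, and this row has at most $3t$ elements. Similarly, for $j\notin J(u,v)$, column $j$ is contained in $I(u,g_jv)$ and has at most $3t$ elements. Since $(u,v)$ is itself light, $(C^{uv})^\circ$ is admissible.

Let $h^{uv}$ be the matrix given by Theorem \ref{thm:local} for $C^{uv}$, $M_{uv}$, $I(u,v)$ and $J(u,v)$. Write $h^{uv}_j$ for its $j$-th column, and $\alpha^{uv}_j$ for the length of the $j$-th column of $(C^{uv}-\Gamma h^{uv})_{\overline{I(u,v)}}$. By Theorem \ref{thm:local} and \eqref{eq:localerrors},
\begin{equation}\label{eq:alpha}
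\sum_{(u,v)\notin B'}\Big(\|M_{uv}-h^{uv}\Gamma\|_F^2+\sum_j(\alpha^{uv}_j)^2\Big)\lesssim\|\mathcal E\|_F^2.
\end{equation}

\medskip\noindent{\em Gluing.}
Define $h=(h_{uf})$ as follows. If $f$ has an endpoint $v$ with $(u,v)\notin B'$, choose one, write $f=e_j(v)$, and put $h_{uf}=h^{uv}_j$. Otherwise put $h_{uf}=0$.

If $h^{uv}_j\ne0$, then $M_{uv}\ne0$ and $j\in J(u,v)$. Thus $h_{uf}\ne0$ implies $(u,v)\in B$ for {\em both} endpoints $v$ of $f$. It follows that $(Hh,hH)$ is carried by $B$. Hence so is
$$(\widetilde C,\widetilde M)=(C-Hh,\ M-hH),$$
and the defect of this pair is still $\mathcal E$.

Let $(u,v)\notin B'$ and $j\in[d]$, and put $v'=g_jv$. Either $h_{u,e_j(v)}=h^{uv}_j$, or else $(u,v')\notin B'$ and $h_{u,e_j(v)}=h^{uv'}_{j^*}$. In the second case, note that column $j$ of $C^{uv}$ equals column $j^*$ of $C^{uv'}$. Restricting to the rows in $[d/2]\setminus(I(u,v)\cup I(u,v'))$ and using (G1), we get
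$$\|h^{uv}_j-h^{uv'}_{j^*}\|_2\le2\big(\alpha^{uv}_j+\alpha^{uv'}_{j^*}\big).$$
The map $(v,j)\mapsto(g_jv,j^*)$ is a bijection, so \eqref{eq:alpha} yields
$$\sum_{(u,v)\notin B'}\sum_j\|h_{u,e_j(v)}-h^{uv}_j\|_2^2\lesssim\|\mathcal E\|_F^2.$$
Now $(hH)_{uv}=\sum_jh_{u,e_j(v)}\Gamma_j$ and $\|\Gamma\|\le2$. Using \eqref{eq:alpha} once more,
\begin{equation}\label{eq:Msmall}
\sum_{(u,v)\notin B'}\|\widetilde M_{uv}\|_F^2\lesssim\|\mathcal E\|_F^2.
\end{equation}

\medskip\noindent{\em The entries of $\widetilde C$.}
Call $(e,v)\in E\times V$ {\em exposed} if $(u,v)\notin B'$ for both endpoints $u$ of $e$. For such a pair write $e=e_i(u)$ and $u'=g_iu$, and let $c^{e,v}$ be the row vector $(\widetilde C_{e,e_j(v)})_{j\in[d]}$. Since $(\widetilde C,\widetilde M)$ is carried by $B$, this vector is supported on $J(u,v)\cup J(u',v)$, a set of size at most $6t$. By (G2) and \eqref{eq:defect},
$$\|c^{e,v}\|_2\lesssim\|c^{e,v}\Gamma\|_2\le\|\mathcal E_{e,v}\|_2+\|\Gamma_i\widetilde M_{uv}\|_2+\|\Gamma_{i^*}\widetilde M_{u'v}\|_2.$$
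We have $\sum_i\|\Gamma_i\widetilde M_{uv}\|_2^2\le4\|\widetilde M_{uv}\|_F^2$. Squaring, summing and using \eqref{eq:Msmall}, we obtain
\begin{equation}\label{eq:Csmall}
\sum_{(e,v)\text{ exposed}}\|c^{e,v}\|_2^2\lesssim\|\mathcal E\|_F^2.
\end{equation}
Setting to zero the blocks counted in \eqref{eq:Msmall} and the entries counted in \eqref{eq:Csmall} turns $(\widetilde C,\widetilde M)$ into a pair carried by $B'$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Assembling the proofs}

\subsubsection{First step: From bounded operators to sparse pairs}

\begin{lemma}\label{lem:start}
Let $1\le p\le2$. Suppose that $CH=HM$ and that every column of $C$ has $\ell_p$ norm at most one. For every integer $1\le k\le\nu/d^5$ there is $Z\subseteq V\times V$ with $|Z|\le d^2k\nu$ and
$$\delta_Z(C,M)\lesssim\sqrt N\,k^{1/2-1/p}.$$
\end{lemma}

\begin{proof}
Let $C'$ keep the $k$ entries of largest absolute value in each column of $C$. The other entries have absolute value at most $k^{-1/p}$, so $\|C-C'\|_F\le\sqrt N\,k^{1/2-1/p}$.

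A column of $H$ has at most $d$ nonzero entries, so a column of $C'H$ has at most $dk$. Let $y$ be a column of $M$, and let $S$ be the support of the corresponding column of $C'H$. Outside $S$, the vector $Hy$ agrees with the corresponding column of $(C-C')H$. Apply Lemma \ref{lem:preimage} to $S$, and keep only the blocks $y_u$ with $u\in U$. Doing this for every column gives a matrix $M'$ with at most $4dk$ nonzero blocks in each of its $r\nu$ columns, and
$$\|M-M'\|_F\le4\|(C-C')H\|_F\le16\|C-C'\|_F.$$

Let $Z$ consist of the pairs $(u,v)$ for which $M'_{uv}\ne0$, or for which $C'_{ef}\ne0$ for some edges $e$ at $u$ and $f$ at $v$. Then $Z$ carries $(C',M')$, and $|Z|\le4dkr\nu+4kN\le d^2k\nu$.
\end{proof}

\subsubsection{Last step: From the diagonal to a scalar}

\begin{lemma}\label{lem:end}
Let $D\ne V$ be a closed set containing all non-simple vertices. Let $(C,M)$ be carried by $B(D)$ and have defect $\mathcal E$. Then $C=\lambda\Id+R+S$, where $\lambda\in\R$, $\rank R\le2d|D|$ and $\|S\|_F\lesssim\|\mathcal E\|_F$.
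\end{lemma}

\begin{proof}
Let $E_0$ be the set of edges with no endpoint in $D$. If $e,f\in E_0$ and $C_{ef}\ne0$, then both endpoints of $f$ are endpoints of $e$. They are simple, so $e=f$. Thus $C$ is diagonal on $E_0\times E_0$. Call its diagonal entries $c_e$.

For $v\notin D$, the sets $I_{B(D)}(v,v)$ and $J_{B(D)}(v,v)$ both equal $\{i:g_iv\in D\}$, which has size at most $t$. Let $\lambda_v$ be the average of $c_e$ over the edges $e\in E_0$ at $v$. Apply Theorem \ref{thm:local} to $C^{vv}-\lambda_v\Id$ and $M_{vv}-\lambda_v\Id$. The error is still $\eps_{vv}$, and $(C^{vv}-\lambda_v\Id)^\circ$ is diagonal with trace zero. By \eqref{eq:localerrors},
\begin{equation}\label{eq:lambdav}
\sum_{v\notin D}\ \sum_{e\in E_0,\ e\ni v}(c_e-\lambda_v)^2\lesssim\|\mathcal E\|_F^2.
\end{equation}

Let $\lambda$ be the average of $\lambda_v$ over $v\notin D$. Put $\phi_v=\lambda_v-\lambda$ outside $D$, and $\phi_v=0$ on $D$. Then $\phi$ has mean zero, and every vertex outside $D$ meets at least $d-t$ edges of $E_0$. Hence
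$$(d-t-2\sqrt d)\|\phi\|_2^2\le\sum_{uv\in E_0}(\lambda_u-\lambda_v)^2\lesssim\|\mathcal E\|_F^2,$$
where the second inequality follows from \eqref{eq:lambdav}. So $d\|\phi\|_2^2\lesssim\|\mathcal E\|_F^2$. Together with \eqref{eq:lambdav}, this gives $\sum_{e\in E_0}(c_e-\lambda)^2\lesssim\|\mathcal E\|_F^2$.

Let $S$ be the restriction of $C-\lambda\Id$ to $E_0\times E_0$. The remainder is supported on at most $d|D|$ rows and $d|D|$ columns.
\end{proof}

\subsubsection{Iteration and choice of parameters}

\begin{theorem}\label{thm:general}
For every $2<q\le\infty$ and every linear $T:X\to X$, there is $\lambda\in\R$ for which \eqref{eq:main} holds with $\Lambda=d^6N^{O(1/\log d)}$.
\end{theorem}

\begin{proof}
Let $1/p+1/q=1$ and $n=\dim X$, and assume that $\|T\|_{X_q}=1$. For each $e\in E$, the functional $x\mapsto(Tx)_e$ has norm at most one on $X_q$. By the Hahn--Banach theorem it is represented by a vector of $\ell_p$ norm at most one. Let $C$ have these vectors as its columns, so that $Tx=C^{\mathsf T}x$ for $x\in X$. Since $C^{\mathsf T}$ preserves $X$, the matrix $C$ preserves $X^\perp$, which is the range of $H$. Hence $CH=HM$ for some $M$.

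Fix an integer $1\le k\le\nu/d^5$. Take $Z$ from Lemma \ref{lem:start}, and then $D$ and $B_0\supseteq\dots\supseteq B_m$ from Theorem \ref{thm:chain}. Applying Theorem \ref{thm:boost} at each of the $m$ steps gives
$$\delta_{B(D)}(C,M)\le N^{O(1/\log d)}\sqrt N\,k^{1/2-1/p}.$$
A pair $(C',M')$ attaining this minimum has defect of norm at most $4\delta_{B(D)}(C,M)$. Applying Lemma \ref{lem:end} to it, we obtain
$$C=\lambda_k\Id+Hh+R+S,\qquad\rank R\le32d^4k,\qquad\|S\|_F\le\Lambda_0\sqrt N\,k^{1/2-1/p},$$
where $1\le\Lambda_0\le N^{O(1/\log d)}$ does not depend on $k$. The matrix $(Hh)^{\mathsf T}$ vanishes on $X$. So $T-\lambda_k\Id$ is the restriction of $R^{\mathsf T}+S^{\mathsf T}$ to $X$, and
\begin{equation}\label{eq:beta}
s_{33d^4k}(T-\lambda_k\Id)\le s_k(S)\le\beta_k,\qquad\text{where }\beta_k=\Lambda_0\sqrt N\,k^{-1/p}.
\end{equation}

It remains to find one $\lambda$ that works for all indices. Let $k$ range over the powers of two in $[1,\nu/d^5]$, and let $\lambda$ be the value of $\lambda_k$ at the largest of them. By \eqref{eq:beta}, $T-\lambda_k\Id$ has norm at most $\beta_k$ on a subspace of $X$ of codimension less than $33\nu/d<n/2$. Any two such subspaces meet nontrivially, so $|\lambda_k-\lambda_{2k}|\le\beta_k+\beta_{2k}$. Since $\beta_{2k}\le\beta_k/\sqrt2$, we get $|\lambda_k-\lambda|\le7\beta_k$. Therefore
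\begin{equation}\label{eq:onelambda}
s_{33d^4k}(T-\lambda\Id)\le8\beta_k.
\end{equation}

If $33d^4\le j\le n$, let $k$ be the largest power of two not exceeding $\min\{j/(33d^4),\,\nu/d^5\}$. Then $k\ge j/d^6$, because $j\le d\nu/2$. So \eqref{eq:onelambda} gives $s_j(T-\lambda\Id)\le8d^6\Lambda_0\sqrt N\,j^{-1/p}$.

If $j<33d^4$, we use $s_1(T)\le\|C\|_F\le\sqrt N$. By \eqref{eq:onelambda} with $k=1$, this implies $|\lambda|\le\sqrt N+8\beta_1$. Hence $s_j(T-\lambda\Id)\le10\Lambda_0\sqrt N\le330d^4\Lambda_0\sqrt N\,j^{-1/p}$.
\end{proof}

\noindent{\bf Proof of Theorems \ref{thm:main} and \ref{thm:variants}.}
Let $N$ be a large integer. By the prime number theorem for arithmetic progressions, there are primes $d-1$ and $\ell$, both congruent to $1$ modulo $4$, such that
$$\tfrac12\sqrt{\log N}\le d\le\sqrt{\log N}\qquad\text{and}\qquad(1-\eta/2)N\le d(\ell+1)/2\le N.$$
Find $G$ by Proposition \ref{prop:good}, in time $2^{O(d^2)}=N^{O(1)}$. Then $X$ is the kernel of the integer matrix $8\sqrt d\,H^{\mathsf T}$, which is computable in polynomial time. Pad the vectors of $X$ with zeros to length $N$. The dimension $(d/2-r)(\ell+1)$ is even and at least $(1-\eta)N$. Theorem \ref{thm:general} now gives Theorem \ref{thm:main}.

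For Theorem \ref{thm:variants}(a), let $d$ instead be a large constant depending on $\eps$ and $\eta$. Each defining equation involves at most $d$ variables. For (b), take $d=\Theta(2^{\sqrt{\log N}})$ and choose $G$ at random, using $dr\le d^2$ bits.
\qed

\bigskip
\noindent{\bf Proof of Corollary \ref{cor:main}.}
Let $\mu_1,\dots,\mu_n$ be the complex eigenvalues of $T$. By Weyl's inequality, the moduli of the eigenvalues of a matrix sum to at most the sum of its singular values. Also $\sum_{j\le n}j^{1/q-1}\le n^{1/q}(1+\ln n)$. So \eqref{eq:main} gives
$$\sum_{i=1}^n|\mu_i-\lambda|\le\frac n\theta\,\|T\|_{X_q},\qquad\text{where }\theta=\frac{n^{1-1/q}}{\Lambda\sqrt N\,(1+\ln n)}.$$
For a projection of rank $m$, the left side is $m|1-\lambda|+(n-m)|\lambda|\ge\min\{m,n-m\}$. Every basis has a partial sum projection of rank $n/2$, so (a) follows. If $T^2=-\Id$, the eigenvalues are $\pm\sqrt{-1}$ and $\lambda$ is real, so the left side is at least $n$. This proves (b).

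For (c), suppose that every element $T$ of the group has norm less than $\theta/4$. Its eigenvalues have modulus one, and $\sum_i|\mu_i-\lambda|\le n/4$. Hence $|\lambda|\ge3/4$ and $|\tr T|\ge n/2$. But the Haar integral of $(\tr T)^2$ is the dimension of the commutant, which is one. This is a contradiction.
\qed

\section{Discussion}\label{sec:discussion}

Our explicit spaces have basis constant $n^{1/2-o(1)}$, while random spaces reach $\Omega(\sqrt n)$. We have not closed this gap, and we end with two comments on it.

\begin{enumerate}
\item {\bf Larger inner matrices.}
The loss in Theorem \ref{thm:main} comes from the bound $d\le\sqrt{\log N}$, which is needed only for the exhaustive search. Explicit matrices satisfying (G1)--(G3) for all large $d$ would make Theorem \ref{thm:variants}(b) deterministic. Property (G2) is a restricted isometry property of order well above $\sqrt d$, so it cannot be certified by coherence alone.

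\item {\bf The number of rounds.}
Our analysis loses a constant in each of $O(\log N/\log d)$ rounds, and a power of $d$ at the two ends. With a single degree $d$ it therefore gives nothing better than $\Lambda=2^{O(\sqrt{\log N})}$. In \cite{GLR10} the number of rounds is reduced to $O(\log\log N)$ by intersecting codes of many different degrees. We do not know whether Theorem \ref{thm:boost} extends to such intersections.
\end{enumerate}

\end{document}
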